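# Wiener's lemma on locally compact groups is a pointwise form of amenability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gröchenig and Strohmer derived Sjöstrand's inversion theorem on abelian groups from Wiener's lemma for convolution-dominated operators. We characterize the locally compact groups and the weights for which that lemma holds: Reiter's condition for amenability must hold pointwise. We deduce the lemma for all compactly generated groups of polynomial growth with all Gelfand–Raikov–Shilov weights. We classify the Lie groups, with any number of components, on which it holds, and find the critical weight exponent on Grigorchuk's group. We also prove that a discrete group is quasi-Hermitian if and only if it has subexponential growth.

## 1. Introduction

All groups are locally compact and second countable, with left Haar measure $|\cdot|$ and identity component $G^\circ$. A *weight* is a continuous function $v:G\to[1,\infty)$ with $v(e)=1$, $v(g^{-1})=v(g)$ and $v(gh)\le v(g)v(h)$. It is a *GRS weight* if $v(g^n)^{1/n}\to1$ for every $g$. A group has polynomial (subexponential) growth if $|K^n|$ grows at most polynomially (subexponentially) for every compact $K$.

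The algebra $CD_v(G)$ of *convolution-dominated operators* consists of the operators
$$
Tf(x)=\int_G t(g,x)f(g^{-1}x)\,dg,\qquad |t(g,x)|\le a(g),\quad a\in L^1_v(G).
$$
We call the Borel function $t$ the *symbol* and $a$ an *envelope* of $T$. With $\|T\|_v=\inf\int av$, this is a Banach $*$-algebra [FGL3]. We omit $v$ when $v=1$. Weakly Borel symbols with values in $B(\mathcal H)$, for a separable Hilbert space $\mathcal H$, give an algebra $CD_v(G;\mathcal H)$ acting on $L^2(G;\mathcal H)$.

We call $CD_v$ *inverse-closed* if $CD_v^+=\mathbb C1+CD_v$ contains the inverse of each of its elements that is invertible on $L^2$.

Gröchenig and Strohmer [GS] showed that this property is what lies behind Sjöstrand's theorem [Sj] on inverses of pseudodifferential operators. Their aim was to find the natural generality of that theorem. This leads to the question: **for which pairs $(G,v)$ is $CD_v(G)$ inverse-closed?**

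### Previous results

* The abelian case is due to Gohberg–Kaashoek–Woerdeman, Baskakov, Kurbatov and Sjöstrand [GKW, Ba, Ku, Sj].
* Fendler, Gröchenig and Leinert [FGL2] treated discrete groups that are amenable and *rigidly symmetric*. The latter means that $L^1(G)\hat\otimes B$ is symmetric for every $C^*$-algebra $B$. Whether symmetry implies rigid symmetry is a question going back to Leptin and Poguntke [LP].
* For non-discrete groups, Fendler and Leinert [FL2] treated groups with relatively compact commutator subgroup. They also treated groups having an amenable, rigidly symmetric lattice that normalizes a relatively compact fundamental domain. They showed that the property fails on the $ax+b$ group [FL1]. Further results concern subalgebras with more regular symbols [FGL3, BB, FL1, FJM]. To my knowledge, the full algebra had not been treated even on the simply connected Heisenberg group.
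* More is known about the subalgebra $L^1_v(G)$ of convolution operators. On compactly generated groups of polynomial growth it is symmetric exactly for GRS weights [Lo2, FGL1]. Symmetry of $L^1(G)$ implies amenability [SW]. Omland [Om] recently showed that for discrete $G$, the algebra $\ell^1(G)$ is symmetric exactly when $G$ is *FC-hypercentral*, that is, has no nontrivial ICC quotient.

### New results

**Definition.** The pair $(G,v)$ satisfies the *pointwise Reiter condition* (PR) if for every $0\le a\in L^1_v(G)$ and every $\varepsilon>0$ there is a nonzero $0\le W\in L^1_v(G)$ with
$$
\int_G a(g)\,\big(W(g^{-1}x)-W(x)\big)_+\,dg\le\varepsilon\,W(x)\qquad\text{for a.e. }x. \tag{1}
$$

Integrating (1) gives $\int a(g)\|W(g^{-1}\cdot)-W\|_1\,dg\le2\varepsilon\|W\|_1$, which is Reiter's condition for amenability.

**Theorem A.** *For every group $G$ and every weight $v$, the following are equivalent.*

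1. *$CD_v(G)$ is inverse-closed.*
2. *Every $Q\in CD_v(G)$ with nonnegative symbol has spectral radius in $CD_v(G)$ at most $\|Q\|_{L^\infty\to L^\infty}$.*
3. *$(G,v)$ satisfies* (PR).
4. *$CD_v(G;\mathcal H)$ is inverse-closed for every separable $\mathcal H$.*

The criterion yields an explicit classification.

**Theorem B.**

1. *Let $G$ be a Lie group, possibly discrete or with infinitely many components. Then $CD(G)$ is inverse-closed if and only if $G$ has polynomial growth and $G/G^\circ$ is FC-hypercentral.*
2. *Let $G$ be a Lie group with these two properties, or any compactly generated group of polynomial growth. Then $CD_v(G)$ is inverse-closed if and only if $v$ is a GRS weight.*
3. *Let $G$ be compactly generated with $CD(G)$ inverse-closed. Then $G$ has subexponential growth. It has polynomial growth unless $G/G^\circ$ has a subquotient that is non-discrete, compactly generated, topologically simple and of intermediate growth.*

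Whether such simple groups exist is a question of Caprace; see [Co, §5]. I have not removed this exception from B(3). It does not affect the other results.

**Corollary C.** *Under* (PR), *the algebra $L^1_v(G)\hat\otimes B$ is symmetric for every $C^*$-algebra $B$. Every compactly generated group of polynomial growth is rigidly symmetric, and so is every symmetric discrete group.*

**Corollary D (Sjöstrand's theorem).** *Assume* (PR). *Let $\pi$ be a projective unitary representation of $G$ on $\mathcal H$. Let $\gamma\in\mathcal H$ satisfy $\int|\langle f,\pi(x)\gamma\rangle|^2dx=\|f\|^2$ for all $f$, and $\langle\pi(\cdot)\gamma,\gamma\rangle\in L^1_v$. Then the operators $A$ satisfying*
$$
|\langle A\pi(y)\gamma,\pi(x)\gamma\rangle|\le h(x^{-1}y)\quad\text{for some }h\in L^1_v(G)
$$
*form an inverse-closed subalgebra of $B(\mathcal H)$.*

For time-frequency shifts on an abelian group, this is the weighted Sjöstrand class [GS, Theorem 4.3]. So Corollary D and Theorem 3 below contain the main theorem of [GS].

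**Corollary E.** *Let $G$ be the first Grigorchuk group, $\alpha_0\approx0.7674$ its growth exponent, and $v(g)=\exp(|g|^\beta)$ with $0<\beta<1$. Then $CD_v(G)$ is inverse-closed if and only if $\beta\ge\alpha_0$.*

Finally we settle the corresponding problem for finitely supported convolution operators. A discrete group is *quasi-Hermitian* if every finitely supported $f=f^*$ has real spectrum in $\ell^1(G)$.

**Theorem F.** *A discrete group is quasi-Hermitian if and only if it has subexponential growth.*

Sufficiency is known. Necessity was proved for elementary amenable groups in [SW].

## 2. Preliminaries

Write $\|T\|$ for the operator norm on $L^2$, $\|T\|_\infty$ for the operator norm on $L^\infty$, and $r_v(T)$ for the spectral radius in $CD_v$. The norm $\|T\|_v$ dominates the operator norms of $T$ on $L^1_v$ and on every $L^p$.

Restricting a symbol to the set $\{g\in K: a(g)\le M\}$, with $K$ and $M$ large, gives a decomposition
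$$
T=S+R, \tag{2}
$$
where $\|R\|_v$ is as small as we like, and the symbol of $S$ is bounded and vanishes for $g$ outside a compact symmetric set $K$. If the symbol of $T$ is nonnegative, so are those of $S$ and $R$.

The first lemma is a form of Hulanicki's lemma [Hu]. It applies equally to $CD_v(G;\mathcal H)$.

**Lemma 1.** *$CD_v$ is inverse-closed if and only if $r_v(T)\le\|T\|$ for all $T\in CD_v$.*

*Proof.* Necessity is clear. Conversely, let $T=T^*\in CD_v$ and put $\Sigma=\sigma_{L^2}(T)\cup\{0\}\subset\mathbb R$. For $\lambda\notin\Sigma$, approximate $1/(z-\lambda)$ on $\Sigma$ by a polynomial $q$ so well that
$$
p(z)=(z/\lambda)\big(1-(z-\lambda)q(z)\big)
$$
satisfies $|p|<1$ on $\Sigma$. Since $p(0)=0$, we have $r_v(p(T))\le\|p(T)\|<1=p(\lambda)$. Hence the spectrum of $T$ in $CD_v^+$ lies in $\Sigma$.

Now let $A\in CD_v^+$ be invertible on $L^2$, and write $A^*A=c+T$ with $T=T^*\in CD_v$. The function $1/(c+z)$ is holomorphic near $\sigma_{L^2}(T)$. If $0\notin\sigma_{L^2}(T)$, extend it by zero near $0$. Holomorphic functional calculus gives $(A^*A)^{-1}\in CD_v^+$, and therefore $A^{-1}\in CD_v^+$. ∎

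**Lemma 2.** *Condition* (PR) *implies*
$$
\lim_{n\to\infty}\Big(\int_{K^n}v\Big)^{1/n}=1\quad\text{for every compact neighbourhood $K$ of $e$.} \tag{3}
$$
*In particular, $G$ has subexponential growth and is unimodular, and $v$ is a GRS weight.*

*Proof.* We may take $K$ symmetric. Let $W$ satisfy (1) with $a=|K|^{-1}1_{K^3}$, and put $W_1(x)=|K|^{-1}\int_KW(u^{-1}x)\,du$. If (1) holds at $z$ and $h\in K^2$, then
$$
W_1(h^{-1}z)=|K|^{-1}\int_{hK}W(g^{-1}z)\,dg\le(1+\varepsilon)W(z).
$$
Given $x\in G$ and $k\in K$, apply this with $h=u^{-1}k$ and $z=u^{-1}kx$, and average over $u\in K$. We obtain $W_1(x)\le(1+\varepsilon)W_1(kx)$.

Choose $x_0$ with $W_1(x_0)>0$. Then $W_1(gx_0)\ge(1+\varepsilon)^{-n}W_1(x_0)$ for $g\in K^n$. Since $W_1\in L^1_v$, we get $\int_{K^n}v=O((1+\varepsilon)^n)$, which proves (3).

For $g\in K$, both $Kg^n$ and $g^nK$ lie in $K^{n+1}$. The first inclusion gives unimodularity, and the second gives the GRS condition. ∎

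## 3. Proof of Theorem A

The implication (4)⇒(1) is trivial.

### (1)⇒(2)

We interpolate spectral radii, as in [Py, SW]. By Lemma 1 and the Riesz–Thorin theorem,
$$
r_v(Q)^n\le\|Q^n\|\le\|Q^n\|_v^{1/2}\,\|Q\|_\infty^{n/2}.
$$
Taking $n$-th roots gives $r_v(Q)\le r_v(Q)^{1/2}\|Q\|_\infty^{1/2}$, as required.

### (2)⇒(3)

We solve a nonlinear equation in the space of bounded functions, and then use (2) to show that the solution is integrable.

By scaling, assume that $a$ is a Borel function with $\int a=1$. Let $f$ be the indicator of a compact neighbourhood of $e$. The map
$$
\Phi W(x)=\frac1{1+\varepsilon}\Big(\varepsilon f(x)+\int a(g)\max\{W(x),W(g^{-1}x)\}\,dg\Big)
$$
is a strict contraction of the bounded nonnegative Borel functions in the supremum norm. Its fixed point $W$ satisfies
$$
\int a(g)\big(W(g^{-1}x)-W(x)\big)_+dg=\varepsilon\big(W(x)-f(x)\big). \tag{4}
$$
Thus $W\ge f$, and inequality (1) holds. It remains to show that $W\in L^1_v$.

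Put
$$
E=\{(g,x):W(g^{-1}x)>W(x)\},\qquad m(x)=\int a(g)1_E(g,x)\,dg\le1.
$$
Let $Q$ have the symbol
$$
q(g,x)=\frac{a(g)1_E(g,x)}{\varepsilon+m(x)}\le\frac{a(g)}\varepsilon .
$$
Then $Q\in CD_v(G)$ and $\|Q\|_\infty\le1/(1+\varepsilon)$. Equation (4) can be rewritten as
$$
W=f_0+QW,\qquad f_0=\frac{\varepsilon f}{\varepsilon+m}\le f .
$$
Hence $W=\sum_{n\ge0}Q^nf_0$. By hypothesis $r_v(Q)<1$, so this series converges in $L^1_v$.

### (3)⇒(4)

Let $T\in CD_v(G;\mathcal H)$. By Lemma 1 it suffices to prove $r_v(T)\le\|T\|$. We use $|\cdot|$ also for the norms of $\mathcal H$ and $B(\mathcal H)$.

By Lemma 2, $G$ is unimodular. Thus $T$ has the kernel $T(x,y)=t(xy^{-1},x)$, and $|T(x,y)|\le a(xy^{-1})$. Enlarge $a\in L^1_v$ so that it is symmetric and bounded away from zero on compact sets.

Fix $\varepsilon,\eta\in(0,1)$, and take $W$ satisfying inequality (1) with $\eta$ in place of $\varepsilon$. Put $A=1+\int a$. Every right translate $U$ of $W$ satisfies, for a.e. $x$,
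$$
\int a(xy^{-1})\big(U(y)-U(x)\big)_+dy\le\eta U(x),\qquad\int a(xy^{-1})U(y)\,dy\le AU(x). \tag{5}
$$
By the second inequality, we may change $W$ on a null set so that it is finite and bounded away from zero on compact sets.

**Step 1: a weighted $L^2$ estimate.** Fix $p,q\in G$, and put
$$
U(x)=W(xq^{-1}),\qquad V(x)=W(xp^{-1}),\qquad\omega=V/U,\qquad\|f\|_\omega^2=\int|f|^2\omega .
$$
Set
$$
\kappa=\eta(1+1/\varepsilon),\qquad\delta=\sqrt{\kappa A},\qquad\rho=(1+\varepsilon)(\|T\|+2\delta)+2\delta .
$$
We claim that
$$
\|Tf\|_\omega\le\rho\|f\|_\omega\qquad\text{for } f\in L^2\cap L^2(\omega). \tag{6}
$$

We use the following Schur test. Suppose that a kernel $Z$ satisfies
$$
\int|Z(x,y)|U(y)\,dy\le\alpha U(x),\qquad\int|Z(x,y)|V(x)\,dx\le\beta V(y).
$$
Then $\|Zf\|_\omega\le\sqrt{\alpha\beta}\,\|f\|_\omega$. Indeed, Cauchy–Schwarz gives
$$
|Zf(x)|^2\le\alpha U(x)\int|Z(x,y)|\,|f(y)|^2U(y)^{-1}dy,
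$$
and we multiply by $\omega(x)$ and integrate.

Write $T=T_0+T_1+T_2$ by restricting the kernel to the sets
$$
E_1=\{U(y)>(1+\varepsilon)U(x)\},\qquad E_2=\{V(x)>(1+\varepsilon)V(y)\}\setminus E_1,
$$
and to the complement $E_0$ of their union.

On $E_1$, the difference $U(y)-U(x)$ is at least $\varepsilon U(x)$, and also at least $\frac\varepsilon{1+\varepsilon}U(y)$. So (5) gives
$$
\int|T_1(x,y)|\,dy\le\kappa,\qquad\int|T_1(x,y)|U(y)\,dy\le\kappa U(x).
$$
By (5) and the symmetry of $a$,
$$
\int|T_1(x,y)|\,dx\le A,\qquad\int|T_1(x,y)|V(x)\,dx\le AV(y).
$$
Hence $T_1$ has norm at most $\delta$ on both $L^2$ and $L^2(\omega)$. Interchanging $(x,U)$ and $(y,V)$ gives the same bounds for $T_2$. In particular, $\|T_0\|\le\|T\|+2\delta$.

On $E_0$ we have $\omega(x)\le(1+\varepsilon)^2\omega(y)$. The values of $T_0f$ on $\{\omega>s\}$ therefore depend only on the values of $f$ on $\{(1+\varepsilon)^2\omega>s\}$. Consequently,
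$$
\begin{aligned}
\|T_0f\|_\omega^2&=\int_0^\infty\|1_{\{\omega>s\}}T_0f\|_2^2\,ds\\
&\le\|T_0\|^2\int_0^\infty\|1_{\{(1+\varepsilon)^2\omega>s\}}f\|_2^2\,ds
=(1+\varepsilon)^2\|T_0\|^2\|f\|_\omega^2 .
\end{aligned}
$$
Adding the three estimates proves (6).

**Step 2: an integrable envelope.** Decompose $T=S+R$ as in (2), with $\|R\|_v<\varepsilon$. Let $M$ bound the symbol of $S$. Put
$$
c=\inf_KW>0,\qquad W_1(x)=\int_KW(kx)\,dk,
$$
so that $W_1\in L^1_v$.

For unit vectors $u,u'\in\mathcal H$, let $\xi=S(\cdot,q)u$ and $\zeta=S(p,\cdot)^*u'$. These functions are supported in $Kq$ and $Kp$ respectively. Therefore
$$
\|\xi\|_\omega^2\le c^{-1}M^2W_1(qp^{-1}),\qquad\|\zeta\|_{1/\omega}^2\le c^{-1}M^2W_1(pq^{-1}).
$$
Since $\langle(ST^jS)(p,q)u,u'\rangle=\langle T^j\xi,\zeta\rangle$, estimate (6) yields
$$
|(ST^jS)(p,q)|\le c^{-1}M^2\rho^j\,H(pq^{-1}),\qquad H(g)=\sqrt{W_1(g)W_1(g^{-1})}.
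$$
The constants do not depend on $p$ and $q$, and $H\in L^1_v$ by Cauchy–Schwarz. Thus $\|ST^jS\|_v=O(\rho^j)$.

Group the words in $S$ and $R$ by the first and last occurrence of $S$:
$$
T^n=R^n+\sum_{i+k=n-1}R^iSR^k+\sum_{i+j+k=n-2}R^i(ST^jS)R^k .
$$
This shows that $r_v(T)\le\max(\varepsilon,\rho)$. Letting $\eta\to0$ and then $\varepsilon\to0$ gives $r_v(T)\le\|T\|$. ∎

## 4. Groups that satisfy the criterion

An *FC-series* of $G$ is an increasing family $(N_\alpha)_{\alpha\le\tau}$ of closed normal subgroups, indexed by ordinals, with $N_0=\{e\}$ and $N_\tau=G$, that has the following property:

> For every $\alpha>0$ and every compact $C\subset N_\alpha$, there is $\beta<\alpha$ such that the image of $C$ in $G/N_\beta$ lies in a compact conjugation-invariant set.

Every nilpotent group has a finite FC-series, as does every discrete virtually nilpotent group. The upper FC-central series of a discrete FC-hypercentral group is an FC-series.

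**Theorem 3.** *If $G$ has an FC-series, then $CD_v(G)$ is inverse-closed if and only if the growth condition (3) holds.*

For abelian $G$, condition (3) follows from the GRS condition, because $K^n\subset F^{n-1}K$ for some finite set $F$.

Induction along such series was used for $L^1(G)$ by Ludwig [Lu] and Omland [Om]. The block argument below is akin to Zheng's proof that FC-central extensions preserve subexponential growth [Zh].

*Proof.* Necessity follows from Theorem A and Lemma 2. Assume (3). We verify the second condition of Theorem A. All operators in this proof have nonnegative symbols.

**Relative norms.** For an operator $P$ with symbol $p$, let $P_x$ be the measure $p(g,x)\,dg$. Composition is given by
$$
(PP')_x=\int\delta_h*P'_{h^{-1}x}\;P_x(dh). \tag{7}
$$
For a closed normal subgroup $N$, put $v_N(gN)=\inf_{n\in N}v(gn)$. This is a weight on $G/N$. Its continuity follows from $v_N(hgN)\le v(h)v_N(gN)$ and $v(e)=1$.

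Let $[P]_N$ be the infimum of $\int_{G/N}Fv_N$ over all Borel $F\ge0$ such that, for a.e. $x$, the image of $P_x$ in $G/N$ has density at most $F$. This quantity is subadditive, and by (7) it is submultiplicative. Moreover,
$$
[P]_N\le[P]_{\{e\}}=\|P\|_v,\qquad[P]_G=\|P\|_\infty .
$$

Fix $Q$ and $\lambda>\|Q\|_\infty$. Let $\alpha$ be the least ordinal with
$$
\lim_{n}\,[Q^n]_{N_\alpha}^{1/n}<\lambda .
$$
We must show that $\alpha=0$. Suppose that $\alpha>0$, and put $M=N_\alpha$. Choose $P=Q^L$ and $\Lambda$ with $[P]_M<\Lambda<\lambda^L$.

**Step 1.** There are a positive measure $\sigma$ on $G$ with $\int v\,d\sigma<\Lambda$ and a compact set $C\subset M$ containing $e$ such that, for a.e. $x$ and all lower semicontinuous $\varphi\ge0$,
$$
\int\varphi\,dP_x\le\int\sup_{c\in C}\varphi(gc)\,\sigma(dg). \tag{8}
$$

To prove this, take $F$ as in the definition of $[P]_M$, with $\int Fv_M<\Lambda$. Let $a$ be an envelope of $P$. For small $\delta>0$, choose a compact $K_0$ with $\int_{G\setminus K_0}av<\delta$.

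The open set $\{g:v(g)<(1+\delta)v_M(gM)\}$ maps onto $G/M$. It therefore contains a compact set $B$ whose image contains $K_0M/M$. Choose a Borel section $s:K_0M/M\to B$, and put
$$
C=\{e\}\cup(M\cap B^{-1}K_0),\qquad\sigma=s_*\big(1_{K_0M/M}\,F\big)+1_{G\setminus K_0}\,a ,
$$
where functions are identified with measures. Every $g\in K_0$ lies in $s(gM)C$, which gives (8). Also $\int v\,d\sigma\le(1+\delta)\int Fv_M+\delta<\Lambda$ for small $\delta$.

**Step 2.** Choose $\beta<\alpha$ such that the image of $C$ in $G/N$, where $N=N_\beta$, lies in a compact conjugation-invariant set $D$. Write $\dot g=gN$. We claim that for a.e. $x$ and all lower semicontinuous $\varphi\ge0$ on $G/N$,
$$
\int\varphi(\dot g)\,(P^m)_x(dg)\le\int\sup_{d\in D^m}\varphi(\dot gd)\,\sigma^{*m}(dg). \tag{9}
$$
For $m=1$ this follows from (8). If it holds for $m$, then by (7) the left side for $m+1$ is at most $\int\psi\,dP_x$, where
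$$
\psi(h)=\int\sup_{d\in D^m}\varphi(\dot h\dot gd)\,\sigma^{*m}(dg).
$$
The function $\psi$ is lower semicontinuous by Fatou's lemma. Applying (8) to it and using $D\dot g=\dot gD$ completes the induction.

**Step 3.** Write $P=S+R$ as in (2), with $\|R\|_v<\Lambda$. The images of the measures $S_x$ in $G/N$ have density at most $c\,1_O$, for a constant $c$ and a relatively compact open set $O$.

Apply (7), and then (9) with $\varphi(y)=1_O(y^{-1}z)$. The image of $(P^mS)_x$ has density at $z$ at most
$$
c\int1_{D^mO}(\dot g^{-1}z)\,\sigma^{*m}(dg).
$$
Hence
$$
[P^mS]_N\le c\,\Lambda^m\int_{D^mO}v_N .
$$
Let $K$ be a compact neighbourhood of $e$ whose image contains $D\cup O$. By Weil's formula, the last integral is at most a constant times $\int_{K^{m+2}}v$. It is therefore subexponential in $m$.

Finally, $P^m=R^m+\sum_{j<m}P^jSR^{m-1-j}$. It follows that $\lim_m[P^m]_N^{1/m}\le\Lambda<\lambda^L$. This contradicts the minimality of $\alpha$. ∎

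## 5. Proof of Theorem B

When no weight is mentioned, (PR) refers to $v=1$.

**Lemma 4.** *Condition* (PR) *passes to open subgroups and to quotients.*

*Proof.* If $a$ is supported in an open subgroup $H$, restrict to $H$ a right translate of $W$ that is nonzero there. For a quotient $G/N$, lift the given function to $0\le a\in L^1(G)$. Then $\dot W(xN)=\int_NW(xn)\,dn$ satisfies (1), since the positive part of an integral is at most the integral of the positive part. ∎

**Lemma 5.** *Let $G$ be discrete, and let $(G,v)$ satisfy* (PR). *Let $\mu$ be a probability measure of finite entropy with $\sum\mu\log v<\infty$. Then $\mu$ has trivial Poisson boundary.*

*Proof.* Apply (1) with $a=\mu/v$. After a right translation and a normalization, $W(e)>0$ and $\sum W=1$. For $g\in\operatorname{supp}\mu$, inequality (1) gives
$$
W(y)\le\big(1+\varepsilon v(g)/\mu(g)\big)W(gy).
$$
By Gibbs' inequality, the entropy of $\mu^{*n}$ is at most
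$$
-\sum_x\mu^{*n}(x)\log W(x)\le-\log W(e)+n\sum_g\mu(g)\log\Big(1+\frac{\varepsilon v(g)}{\mu(g)}\Big).
$$
The last sum tends to $0$ with $\varepsilon$, by dominated convergence. So the asymptotic entropy of $\mu$ vanishes, and the entropy criterion [KV] applies. ∎

By [FHTV], a countable group that is not FC-hypercentral carries a non-degenerate measure of finite entropy with nontrivial Poisson boundary. Thus **a discrete group with (PR) is FC-hypercentral**. If it is also finitely generated, it is virtually nilpotent (see [FHTV]).

We use three further known facts.

* **(G1)** Subexponential growth implies amenability, and passes to closed subgroups and quotients [Gu].
* **(G2)** A compactly generated group has polynomial growth if it has a finite FC-series [Lo2]. Conversely, if it has polynomial growth, it has a compact normal subgroup with Lie quotient [Lo1]. The component group of this quotient is virtually nilpotent by Gromov's theorem.
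* **(G3)** On a compactly generated group of polynomial growth, every GRS weight satisfies $(\sup_{K^n}v)^{1/n}\to1$ for compact neighbourhoods $K$ of $e$ [FGL1].

The next lemma is standard structure theory, and we include the argument.

**Lemma 6.** *Let $G$ be a Lie group of subexponential growth. If $G/G^\circ$ has an FC-series (a finite FC-series), then so does $G$.*

*Proof.* We construct a finite initial segment ending at $G^\circ$. Its first term is the largest compact normal subgroup of $G^\circ$. Passing to the quotient, we may assume that this subgroup is trivial. The nilradical $N$ of $G^\circ$ is then simply connected.

Let $R$ be the radical of $G^\circ$. By amenability, $G^\circ/R$ is compact. Derivations of $\mathfrak g$ map $\mathfrak r$ into $\mathfrak n$, and $\operatorname{Aut}\mathfrak g$ has finitely many components. So $G$ acts on $R/N$ through a finite group. It remains to treat $N$.

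All eigenvalues of each $g\in G$ on the vector space $N/[N,N]$ have modulus one. Otherwise, conjugating a unit ball by $g^{\pm n}$ would produce exponentially long segments at word length $O(n)$, and $G/[N,N]$ would have exponential growth. The same holds on every factor of the lower central series of $N$, since these factors are quotients of tensor powers of $N/[N,N]$.

Refine the lower central series so that its factors are irreducible real $G$-modules. On each factor, $G$ acts by a bounded group of matrices. Indeed, these matrices span a simple algebra, on which the trace form is nondegenerate, and all the traces $\operatorname{tr}(gh)$ are bounded by the dimension. The refined series, followed by $R$ and $G^\circ$, is the required segment. ∎

**Proof of B(1) and B(2).** Let $G$ be a Lie group with $CD(G)$ inverse-closed. By Theorem A and Lemmas 2, 4 and 5, $G$ has subexponential growth and $G/G^\circ$ is FC-hypercentral. Each compactly generated open subgroup then has a virtually nilpotent component group. It has polynomial growth by Lemma 6 and (G2). Hence so does $G$.

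Conversely, every group in B(2) has an FC-series, by Lemma 6 and (G2). If $v$ is a GRS weight, then (G3), applied to compactly generated open subgroups, gives (3). Theorem 3 shows that $CD_v(G)$ is inverse-closed. The GRS condition is necessary by Lemma 2. ∎

For B(3) we need a version of Milnor's lemma [Mi].

**Lemma 7.** *Let $H$ be compactly generated and of subexponential growth. Let $O$ be an open normal subgroup with $H/O$ virtually nilpotent. Then $O$ is compactly generated.*

*Proof.* Passing to finite index and using a polycyclic series, we may assume $H/O\cong\mathbb Z$. Let $t$ map to a generator. There is a compact neighbourhood $B\subset O$ of $e$ such that the sets $B_i=t^iBt^{-i}$, $i\in\mathbb Z$, generate $O$. Put $O_n=\langle B_0,\dots,B_n\rangle$.

Suppose that for every $n\ge1$ there is $c_n\in B_n\setminus O_{n-1}$. The $2^n$ products $c_n^{e_n}\cdots c_1^{e_1}$, with $e_i\in\{0,1\}$, lie in distinct left cosets of the open subgroup $O_0$. They have length at most $3n$ in $B\cup\{t^{\pm1}\}$. This contradicts subexponential growth.

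Hence $tO_nt^{-1}\subset O_n$ for some $n$, so $O_n$ contains every $B_i$ with $i\ge0$. The same argument applies to $t^{-1}$. ∎

**Proof of B(3).** Subexponential growth follows from Lemma 2. We use two results of Caprace and Monod [CM, Corollary 4.1 and Theorem A] on a compactly generated, totally disconnected group $L$. Let $\operatorname{Res}L$ be the intersection of its open normal subgroups.

* The group $L/\operatorname{Res}L$ has a compact open normal subgroup.
* If $L$ is non-compact and has no infinite discrete quotient, then some closed cocompact normal subgroup of $L$ has a non-compact, non-discrete, topologically simple quotient.

Let $H=G/G^\circ$, and let $L$ be a compactly generated open subgroup of $H$. By Lemmas 4 and 5, every discrete quotient of $L$ is finitely generated and virtually nilpotent. Such a quotient has a largest finite normal subgroup. So $L/\operatorname{Res}L$ has a largest compact normal subgroup. Its preimage $L^\flat$ is open and topologically characteristic in $L$, and $L/L^\flat$ is virtually nilpotent.

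By Lemma 7, $O=H^\flat$ is compactly generated. The subgroup $O^\flat$ is open and normal in $H$, so it contains $\operatorname{Res}H$. Hence $O/O^\flat$ is finite, and $O/\operatorname{Res}O$ is compact. Thus $O$ has no infinite discrete quotient.

If $O$ is not compact, we obtain a non-compact, non-discrete, compactly generated, topologically simple subquotient of $H$. Its growth is subexponential by (G1), and is not polynomial by (G2). This is the stated exception.

If $O$ is compact, its preimage in $G$ is open, normal and almost connected. This preimage has a largest compact normal subgroup $C$, with Lie quotient. Then $G/C$ is a Lie group with (PR). By B(1) it has polynomial growth, and so does $G$. ∎

## 6. Proofs of the corollaries

**Corollary C.** An element $F\in L^1_v(G;B)=L^1_v(G)\hat\otimes B$ takes its values, almost everywhere, in a separable $C^*$-algebra. So we may assume $B\subset B(\mathcal H)$ with $\mathcal H$ separable. Convolution $F\mapsto T_F$ is an isometric $*$-embedding into $CD_v(G;\mathcal H)$. By Theorem A and Lemma 1,
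$$
r(F)\le\|T_F\|=\|T_{F^*F}\|^{1/2}\le r(F^*F)^{1/2}.
$$
This is Pták's criterion for symmetry [Pt].

The claim on polynomial growth now follows from B(2). A symmetric discrete group is FC-hypercentral by [Om], so it satisfies (PR) by B(1). ∎

**Corollary D.** The group $G$ is unimodular, so $Jf(x)=\langle f,\pi(x^{-1})\gamma\rangle$ defines an isometry $J:\mathcal H\to L^2(G)$. The kernel of $JAJ^*$ is $\langle A\pi(y^{-1})\gamma,\pi(x^{-1})\gamma\rangle$.

Thus $A$ belongs to the class exactly when $JAJ^*\in CD_v(G)$. Here the reproducing formula turns an almost-everywhere envelope $h$ into the everywhere envelope $h_0*h*h_0$, where $h_0=|\langle\pi(\cdot)\gamma,\gamma\rangle|$. In particular the class is an algebra, and $P=JJ^*\in CD_v(G)$.

If $A$ is invertible and belongs to the class, then $JAJ^*+1-P\in CD_v^+$ has the inverse $JA^{-1}J^*+1-P$. This inverse lies in $CD_v^+$ by Theorem A. Multiplying it by $P$ gives $JA^{-1}J^*\in CD_v(G)$. ∎

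**Corollary E.** Let $\beta<\alpha<\alpha_0$. Erschler and Zheng [EZ] construct a measure of finite entropy with nontrivial Poisson boundary and $\mu(|g|\ge r)=O(r^{-\alpha})$. It satisfies $\sum\mu\log v<\infty$. So (PR) fails by Lemma 5.

For $\beta\ge\alpha_0$ we use the method of Pytlik [Py] and Samei–Shepelska [SS]. Balls of radius $n$ have at most $\exp(Cn^{\alpha_0})$ elements [Bar]. Hence $\sum v^{-p}<\infty$ for large $p$.

If $|h|\le|g|$, then $v(gh)$ and $v(hg)$ are both at most $v(g)v(h)^\beta$. Therefore $\|T^2\|_v\le2\|T\|_v\|T\|_{v^\beta}$. The matrix entries of $T$ are bounded by $\|T\|$, so Hölder's inequality gives
$$
\|T\|_{v^\beta}\le\|T\|^s\,\|T\|_v^{1-s}\Big(\sum v^{(\beta-1+s)/s}\Big)^s .
$$
The sum is finite for small $s>0$. Applying these two estimates to $T^n$ and taking $n$-th roots yields $r_v(T)^2\le r_v(T)^{2-s}\|T\|^s$. Lemma 1 finishes the proof. ∎

## 7. Proof of Theorem F

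Samei and Wiersma [SW] show that $G$ is quasi-Hermitian if and only if every finitely supported $f$ has the same spectrum in $\ell^1(G)$ as in the regular representation $\lambda$. They also record that this holds under subexponential growth.

Suppose that a finite symmetric set $S\ni e$ has $\theta=\inf_n|S^n|^{1/n}>1$. It suffices to find a finitely supported $f$ with $r_{\ell^1}(f)>\|\lambda(f)\|$.

Let $B=S^L$ and $N=|B|$. Let $z=(z_{g,h})_{g,h\in B}$ be a matrix of independent variables, uniformly distributed on the unit circle. Put
$$
f_z=\sum_{g,h\in B}z_{g,h}\,\delta_{gh}.
$$

**The operator norm.** The operator $\lambda(f_z)$ is the product of the row $(\lambda(g))_g$, the matrix $z\otimes1$ and the column $(\lambda(h))_h$. Thus $\|\lambda(f_z)\|\le N\|z\|$. Also
$$
\mathbb E\|z\|^4\le\mathbb E\operatorname{tr}(zz^*zz^*)\le2N^3 .
$$
By Jensen's inequality,
$$
\mathbb E\log\|\lambda(f_z)\|\le\tfrac74\log N+\tfrac14\log2. \tag{10}
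$$

**The spectral radius.** For each $y\in S^{2Lm}$, the value $f_z^{*m}(y)$ is a nonzero polynomial in $z$ with integer coefficients. Its Mahler measure is therefore at least one, that is, $\mathbb E\log|f_z^{*m}(y)|\ge0$. This follows from Jensen's formula, applied to one variable at a time.

The arithmetic–geometric mean inequality over $y\in S^{2Lm}$ now gives
$$
\mathbb E\log\|f_z^{*m}\|_1\ge\log|S^{2Lm}|\ge2Lm\log\theta .
$$
The functions $m^{-1}\log\|f_z^{*m}\|_1$ are bounded above by $2\log N$. By the reverse Fatou lemma,
$$
\mathbb E\log r_{\ell^1}(f_z)\ge2L\log\theta. \tag{11}
$$

Since $L^{-1}\log N\to\log\theta>0$, the right side of (11) exceeds that of (10) for large $L$. Some $z$ therefore satisfies $r_{\ell^1}(f_z)>\|\lambda(f_z)\|$. ∎
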